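\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\xx}{\boldsymbol x}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\MCM}{\mathsf{MCM}}
\newcommand{\uh}{\underline{\mathsf h}}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Tor}{\mathsf{Tor}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
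\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{s}[theorem]{}
\numberwithin{equation}{section}

\begin{document}

\title[The second Brauer--Thrall conjecture for $\MCM$ modules]
{The second Brauer--Thrall conjecture for Cohen--Macaulay isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C14, 16G60, 13H10, 13H15, 14B05}
\keywords{Brauer--Thrall conjectures, $\uh$-length, balanced big Cohen--Macaulay
modules, finite and countable Cohen--Macaulay type, minimal multiplicity}

\begin{abstract}
Let $(R,\m,k)$ be a complete equicharacteristic Cohen--Macaulay local ring with
$k$ infinite and perfect. We prove that if $R$ is an isolated singularity of
infinite $\CM$-type, then infinitely many integers occur as the $\uh$-length of
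infinitely many indecomposable maximal Cohen--Macaulay modules, and likewise for
multiplicity. This is the second Brauer--Thrall conjecture for these rings. It
strengthens a theorem of Bahlekeh, Fotouhi and Salarian, and it answers a
question of Huneke and Leuschke on countable $\CM$-type. For algebraically closed
$k$ of any characteristic, we also prove the Eisenbud--Herzog conjecture that
finite $\CM$-type forces minimal multiplicity in dimension at least two, and we
show that the two known non-Gorenstein rings of finite $\CM$-type and dimension
at least three are the only ones. The main tool is the annihilator of the stable
endomorphism ring, studied along families of linear sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two Brauer--Thrall conjectures describe how many indecomposable modules a
finite-dimensional algebra of infinite representation type must have. The first,
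a theorem of Roiter, says that their dimensions are unbounded. The second says
that, over an infinite field, infinitely many dimensions are each attained by
infinitely many of them. It lies much deeper, and was proved over algebraically
closed fields by Bautista \cite{Ba} and Bongartz \cite{Bo}.

Both statements make sense for the maximal Cohen--Macaulay ($\MCM$) modules over
a complete Cohen--Macaulay local ring $(R,\m,k)$; see the survey \cite{LW2}. The
ring has \emph{finite} (resp.\ \emph{countable}) \emph{$\CM$-type} if it has
finitely (resp.\ countably) many indecomposable $\MCM$ modules up to isomorphism.
With size measured by multiplicity, the first conjecture was proved by Dieterich
and Yoshino for equicharacteristic isolated singularities with perfect residue
field \cite{Di,Yo}.

Bahlekeh, Fotouhi and Salarian \cite{BFS} measure a module $M$ by its
\emph{$\uh$-length}, the length of $\uh(M)=\underline{\Hom}_R(M,M\oplus G)$,
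where $G\to k$ is the minimal $\MCM$-approximation. A balanced big $\CM$ module
$M$ has an \emph{$\m$-primary cohomological annihilator} if a power of $\m$ kills
$\uh(M)$. It is \emph{of finite $\CM$-type} if it is a direct sum of copies of
finitely many indecomposable $\MCM$ modules. They prove that if an isolated
singularity has such a module which is not of finite $\CM$-type, then the
indecomposable $\MCM$ modules have unbounded $\uh$-length
\cite[Theorem 1.2]{BFS}. They deduce the first conjecture for $\uh$-length, and
they characterize finite $\CM$-type by decomposition properties of big modules.
Characterizations of the latter kind were obtained for orders in \cite{PR,Na}.

The second conjecture was known in dimension at most one \cite[\S2]{LW2}, and for
isolated hypersurface singularities over algebraically closed fields
\cite{Di,PoR}. In general it is known that one infinite family of
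indecomposables of constant size produces infinitely many
\cite[Theorem 5.3]{LW2}, \cite{FMS}. The problem is to find the first family. We
solve it in the setting of the Dieterich--Yoshino theorem.

\begin{theorem}\label{A}
Let $R$ be a complete equicharacteristic Cohen--Macaulay isolated singularity
with infinite perfect residue field. Suppose that $R$ is not of finite
$\CM$-type; this holds if some balanced big $\CM$ module with an $\m$-primary
cohomological annihilator is not of finite $\CM$-type. Then, for infinitely many
$n$, there are infinitely many non-isomorphic indecomposable $\MCM$ modules of
$\uh$-length $n$. The same is true for multiplicity.
\end{theorem}

The conclusion fails over finite fields (see \ref{red}(a)) and for the
non-isolated singularity $k[[x,y]]/(y^2)$. We do not treat mixed characteristic
or imperfect residue fields. The proof also answers a question of Huneke and
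Leuschke \cite{HL2}, which is recorded as open in \cite{HY}.

\begin{cor}\label{B}
A complete equicharacteristic Cohen--Macaulay isolated singularity of countable
$\CM$-type with uncountable perfect residue field has finite $\CM$-type.
\end{cor}

These results rest on two structure theorems, which need no assumption on the
singular locus. After the preliminaries of Section 2, we prove the following in
Section 3; see Theorem \ref{minmult}.

\begin{theorem}\label{C}
Let $R$ be a complete Cohen--Macaulay local ring with algebraically closed
coefficient field $k$. Assume that $R$ has finite $\CM$-type, or that $k$ is
uncountable and $R$ has countable $\CM$-type. If $\dim R\ge2$, then $R$ has
minimal multiplicity. In particular, if $R$ is moreover Gorenstein, then it is a
hypersurface.
\end{theorem}

For finite type this is the Eisenbud--Herzog conjecture
\cite[Conjecture 7.21]{LW1} for such rings; see \cite{KT} for its recent status.
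Section 4 gives the classification below; see Theorem \ref{class}.

\begin{theorem}\label{D}
Let $R$ be as in Theorem \ref{C}, with $\dim R\ge3$. If $R$ is not a
hypersurface, then it is isomorphic to one of the three-dimensional rings
\[
R_{\rm scr}=k[[x,y,z,u,v]]\Big/I_2\begin{pmatrix}x&y&u\\y&z&v\end{pmatrix},
\qquad R_{\rm ver}=k[[x^2,y^2,z^2,xy,xz,yz]].
\]
\end{theorem}

These are the two examples of Auslander and Reiten \cite{AR}. In characteristic
zero, the rings of finite $\CM$-type that are hypersurfaces or have dimension at
most two were determined in the 1980s \cite{BGS,Yo}, so Theorem \ref{D} completes
the list. The standard graded case is due to Eisenbud and Herzog \cite{EH}; see
\cite{FP} for the other representation types of reduced graded rings.

Section 5 treats dimension two by means of the Auslander--Reiten quiver. In
Section 6 we prove Theorem \ref{A} and extend the characterization of finite
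$\CM$-type given in \cite{BFS}.

Our method is to attach to each linear section of $\Spec R$ an $\MCM$ module of
bounded multiplicity, whose stable endomorphisms are killed by the equations of
the section. If there are few modules, one annihilator must contain the equations
of all the sections. Distinguishing modules by associated ideals is an idea of
Buchweitz, Greuel and Schreyer \cite{BGS}, and annihilators of $\Ext$ are used in
this way in \cite{HL2}.

\section{Preliminary results}

In this section we introduce two finiteness conditions, prove the avoidance lemma
behind Sections 3 and 4, and deal with extensions of the residue field.

\begin{conv}
Throughout, $(R,\m,k)$ is a complete Cohen--Macaulay local ring with a perfect
coefficient field $k$, which is infinite unless stated otherwise. It has
dimension $d$, multiplicity $e$ and canonical module $\omega$. Modules are
finitely generated unless called big, and $\Omega^i$ denotes the $i$th syzygy. We
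fix a $k$-subspace $V\subseteq\m$ complementary to $\m^2$ and call its elements
\emph{linear forms}. For an $\MCM$ module $M$, the number of generators and the
multiplicity satisfy $\mu(M)\le e(M)\le e\,\mu(M)$.
\end{conv}

\begin{dfn}
We call $R$ \emph{discrete} (resp.\ \emph{thin}) if, for every $n$, there are
finitely many (resp.\ fewer than $|k|$) isomorphism classes of $\MCM$ modules of
multiplicity at most $n$.
\end{dfn}

One may equally count only indecomposable modules. Discrete rings are thin, and
so are rings of countable $\CM$-type when $k$ is uncountable. A discrete ring is
an isolated singularity by \cite[Theorem 1]{HL1}.

\begin{s}
Let $\fa(M)$ be the annihilator of $\underline{\Hom}_R(M,M)$. It consists of the
elements $y$ such that $y\cdot 1_M$ factors through a free module. This property
of $y$ passes to direct summands of $M$, and to the $S$-module $M\otimes_RS$ for
any quotient ring $S$. If $\fa(M)\not\subseteq\p$, then $M_\p$ is free. If
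$yL=0$, then $y$ is null-homotopic on a free resolution of $L$, so
$y\in\fa(\Omega^iL)$ for $i\ge1$.
\end{s}

\begin{lemma}\label{avoid}
Let $k$ be algebraically closed and $R$ thin. Let $\lambda:Z\to V$ be a morphism
from an irreducible variety. Suppose that for each $z\in Z(k)$ we are given an
$\MCM$ module $M_z$ with $\lambda(z)\in\fa(M_z)$, and that the $e(M_z)$ are
bounded. Then some $\fa(M_z)$ contains the linear span of $\lambda(Z)$.
\end{lemma}

\begin{proof}
Otherwise the sets $\lambda^{-1}(V\cap\fa(M_z))$ are proper closed subsets
covering $Z(k)$, and there are fewer than $|k|$ of them. No irreducible variety
has such a cover: Noether normalization reduces this to affine space, where one
restricts to a suitable hyperplane and uses induction.
\end{proof}

\begin{s}\label{red}
Let $R$ be an isolated singularity. For a field $K\supseteq k$, put
$R_K=R\,\widehat\otimes_kK$. There is a system of parameters $z_1,\dots,z_d$ that
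kills $\Ext^1_R(M,-)$ for every $\MCM$ module $M$. It is constructed in
\cite[Chapter 6]{Yo} inside a sum of Noether differents. These commute with flat
base change, so it has the same property over every $R_K$. Put
$\q=(z_1^2,\dots,z_d^2)$ and $\Lambda=R/\q$. The following hold for $\MCM$
$R_K$-modules $M$ and $M'$, also when $k$ is finite.
\begin{itemize}
\item[(a)] If $M/\q M\cong M'/\q M'$, then $M\cong M'$. If $M$ is
indecomposable, then so is $M/\q M$ \cite[Lemma 4.2]{LW2}.
\item[(b)] $M$ is a direct summand of $\Omega^d_{R_K}(M/\q M)$
\cite[Proposition 2.2]{Ta}.
\end{itemize}
Bounding $e(M)$ is equivalent to bounding the length of $M/\q M$.
\end{s}

\begin{lemma}\label{field}
Let $R$ be an isolated singularity.
\begin{enumerate}
\item Suppose that $k$ is algebraically closed and $R$ is discrete. For every
$\MCM$ $R_K$-module $M$, there is a $\Lambda$-module $N$ with
$M/\q M\cong N\otimes_kK$.
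\item If $R$ is thin, then $R_{\bar k}$ is discrete.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Spec A$ be the $k$-scheme of $\Lambda$-module structures on $k^l$, and let
$\mathcal N$ be the universal module. Let $\mathcal S$ be its $d$th syzygy in a
free resolution over the noetherian ring $R\otimes_kA$. Since $\mathcal N$ is
$A$-flat, this resolution induces an $R_K$-free resolution of the module $N$
given by any $K$-point. Let $\mathcal C_l$ be the set of points at which the
fibre of $\mathcal N$ is a direct summand of the fibre of
$\mathcal S/\q\mathcal S$. This condition is insensitive to field extension, and
$\mathcal C_l$ is constructible by generic freeness and Chevalley's theorem. By
\ref{red} and the Krull--Schmidt theorem, a $K$-point $N$ lies in $\mathcal C_l$
if and only if $N\cong M/\q M$ for an $\MCM$ $R_K$-module $M$.

(1) Here $\mathcal C_l$ is a finite union of $\mathrm{GL}_l$-orbits of
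$k$-points. So $M/\q M$ and some $N\otimes_kK$ become isomorphic over $\bar K$.
By the Noether--Deuring theorem they are isomorphic.

(2) Suppose that some $\mathcal C_l(\bar k)$ has infinitely many orbits. Choose
in it an irreducible locally closed subset $Z$ of least dimension that meets
infinitely many orbits. Then $Z$ lies in the closure of no orbit that it meets.
Take a point of $Z$ whose orbit has maximal dimension, and join it by an
irreducible curve in $Z$ to a point outside the closure of that orbit. This curve
meets each orbit in a finite set.

The curve is defined over a finite extension of $k$. Mapping it to the affine
line, we see that it has $|k|$ points defined over extensions $K/k$ of bounded
degree. Each gives an $\MCM$ $R_K$-module $M$, which is an $\MCM$ $R$-module of
bounded multiplicity. The $\Lambda\otimes_k\bar k$-module given by the point is a
summand of $(M/\q M)\otimes_k\bar k$. So each isomorphism class of $R$-modules
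arises from only finitely many points, and $R$ is not thin.
\end{proof}

\section{Thin rings have minimal multiplicity}

In this section $k$ is algebraically closed, $R$ is thin, and $r=d-1\ge1$. We
apply Lemma \ref{avoid} to syzygies of the normalizations of general curve
sections. For countable $\CM$-type, the first lemma is due to Huneke and Leuschke
\cite{HL2}.

\begin{lemma}\label{sing}
The singular locus of $R$ has dimension at most one. In particular, $R$ is
reduced.
\end{lemma}

\begin{proof}
Let $\p$ be a prime with $\dim R/\p\ge2$. For $x\in V\setminus\p$ put
$M_x=\Omega^d(R/(\p,x))$. Then $x\in\fa(M_x)$ and
$\mu(M_x)\le\beta_d(R/\p)+\beta_{d-1}(R/\p)$, where $\beta_i$ denotes the $i$th
Betti number. By Lemma \ref{avoid}, $\m\subseteq\fa(M_x)$ for some $x$. A minimal
prime $\p'$ of $(\p,x)$ differs from $\m$, so $(R/(\p,x))_{\p'}$ has finite
projective dimension. Hence so does $(R/\p)_{\p'}$, and $R_\p$ is regular.
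\end{proof}

The next lemma is a transversality statement for limits of tangent spaces, of the
kind familiar from the work of L\^e and Teissier on the Nash blow-up.

\begin{lemma}\label{der}
For $\xx=(x_1,\dots,x_r)$ in a dense open subset of $V^r$, the following hold.
\begin{enumerate}
\item There is $z\in V$ such that $(\xx,z)$ is a minimal reduction of $\m$.
\item The ring $C=R/(\xx)$ is reduced. If $B$ is its normalization, there are
$k$-derivations $\delta_1,\dots,\delta_r:R\to B$ with $\delta_i(x_i)=1$ and
$\delta_i(x_j)=0$ for $j\neq i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is standard. Let $U$ be the regular locus of
$\Spec R\setminus\{\m\}$. By Lemma \ref{sing}, $U$ is dense, and for general
$\xx$ it contains the minimal primes of $(\xx)$. The module $\mathcal D$ of
continuous differentials of $R$ over $k$ is a quotient of $R\otimes_kV$. It is
locally free of rank $d$ on $U$, by the Jacobian criterion \cite[\S30]{Ma}. Thus
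$\m$ and $\mathcal D$ define a morphism $U\to\PP\times\mathbb G$, where $\PP$ and
$\mathbb G$ parametrize the quotients of $V$ of dimension $1$ and $d$. The
closure $\widetilde U$ of its graph in $\Spec R\times\PP\times\mathbb G$ has
dimension $d$, so its fibre $\Phi$ over $\m$ has dimension at most $r$.

Fix a point $(\ell,T)\in\Phi$, with $\ell:V\to k$ and $V\to T$ the two quotients.
The image of $\ker\ell$ in $T$ has dimension at least $r$. So the tuples in
$(\ker\ell)^r$ that become linearly dependent in $T$ form a proper closed subset
of $(\ker\ell)^r$, of codimension at least $r+1$ in $V^r$. Since $\dim\Phi\le r$,
a general $\xx$ lies in none of these subsets.

Let $\p$ be a minimal prime of $(\xx)$, and let $B'$ be the normalization of
$R/\p$, a discrete valuation ring. The map $\Spec B'\to\Spec R$ lifts to
$\widetilde U$; let $(\ell,T)$ be the image of the closed point. The two
tautological quotients pull back to $\m B'$ and to
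$F=(\mathcal D\otimes_RB')/\text{torsion}$. The $x_i$ vanish in $\m B'$, so they
lie in $\ker\ell$, and therefore they are independent in $T$. This means that
$dx_1,\dots,dx_r$ are part of a basis of $F$. The dual basis gives derivations
$R\to B'$ with the required values.

These derivations kill $\p^2$. Hence $\xx$ is a regular system of parameters of
the $r$-dimensional regular ring $R_\p$. So the Cohen--Macaulay ring $C$ is
reduced, and $B$ is the product of the rings $B'$.
\end{proof}

\begin{theorem}\label{minmult}
Let $k$ be algebraically closed and let $R$ be thin with $d\ge2$. Then $R$ has
minimal multiplicity, that is, $e=\dim_kV-d+1$.
\end{theorem}

\begin{proof}
For $\xx$ as in Lemma \ref{der}, the module $M_{\xx}=\Omega^r_RB$ is $\MCM$, and
$x_1\in\fa(M_{\xx})$. We have $\m B=zB$, and $B/zB$ has length $e$, so
$B/zB\cong k^e$. Since $z$ kills $\Tor^R_r(B,k)$, this space embeds in
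$\Tor^R_r(B/zB,k)$. Thus $\mu(M_{\xx})\le e\beta_r(k)$. By Lemma \ref{avoid} we
may fix $\xx$ with $\m\subseteq\fa(M_{\xx})$.

Let $\varepsilon^2=0$. The ring homomorphism $R\to B[\varepsilon]$,
$a\mapsto a+\varepsilon\delta_i(a)$, makes $B[\varepsilon]$ an extension of the
$R$-module $B$ by itself. Call its class $\theta_i$, and put
$\theta=\theta_1\cdots\theta_r\in\Ext_R^r(B,B)$. The Koszul complex on $\xx$
identifies $\Ext^*_R(C,B)$ with the exterior algebra over $B$ on generators
$e_1,\dots,e_r$. On the $i$th extension, $x_i$ acts as $\varepsilon$ and the
other $x_j$ act as zero. So the connecting map given by $\theta_i$ is
$\pm e_i\wedge-$. Therefore restriction along $C\subseteq B$ sends $\theta$ to
$\pm1\in B=\Ext^r_R(C,B)$.

Let $y\in\m$. The class $\theta$ is represented by a map $M_{\xx}\to B$, so
$y\theta$ is represented by a map that factors through a free module. Thus
\[
y\theta=\sum_jb_j\circ\xi_j,\qquad \xi_j\in\Ext^r_R(B,R),\quad
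b_j\in\Hom_R(R,B)=B.
\]
On $C$-modules we have $\Ext^r_R(-,R)\cong\Hom_C(-,C)$. So the restriction of
$\xi_j$ to $\Ext_R^r(C,R)=C$ lies in the conductor $\mathfrak c=(C:B)$.
Restricting the displayed equation gives $y\in\mathfrak cB=\mathfrak c$.

Hence $\m B\subseteq C$, so that $\m C=\m B=zB$ and $\m^2C=z\m C$. The maximal
ideal of $R/(\xx,z)$ therefore has square zero, and the length $e$ of this ring
is $1+\dim_kV-d$.
\end{proof}

A Gorenstein ring of minimal multiplicity has $e\le2$ and is a hypersurface, so
Theorem \ref{C} follows.

\section{Thin rings of dimension at least three}

In this section $k$ is algebraically closed, and $R$ is thin, has dimension
$d\ge3$, and is not a hypersurface. By Theorem \ref{minmult} it has minimal
multiplicity $e\ge3$. We first determine $X=\Proj\gr_\m R\subseteq\PP^{d+e-2}$,
which a priori may be reducible or non-reduced, and then recover $R$ from $X$.

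\begin{s}\label{gr}
We recall some facts about rings of minimal multiplicity. Since
$\m^2=J\m$ for a minimal reduction $J$, the Valabrega--Valla criterion shows that
$\gr_\m M$ is Cohen--Macaulay for every $\MCM$ module $M$; for $M=R$ see
\cite{Sa}. Its Hilbert series is
\[
\bigl(\mu(M)+(e(M)-\mu(M))t\bigr)/(1-t)^d .
\]
Also $\mu(\omega)=e-1$ and $e(\omega)=e$. A sequence of linear forms that cuts
$X$ properly is regular on $\gr_\m R$. Dividing by it commutes with $\gr$ and
preserves minimal multiplicity.

For a regular element $x\in\m\setminus\m^2$, the splitting
$\m/x\m\cong k\oplus\m/(x)$ gives
\begin{equation}\label{syz}
\Omega^j_Rk\otimes_RR/(x)\cong\Omega^j_{R/(x)}k\oplus\Omega^{j-1}_{R/(x)}k
\qquad(j\ge1).
\end{equation}

For an equidimensional projective Cohen--Macaulay scheme $W$, let $\nu(W)$ be the
number of its irreducible components, counted with multiplicity. If a hyperplane
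$H$ cuts $W$ properly, the cycle $[W\cap H]$ equals $[W]\cdot H$. For
$\dim W\ge2$ it follows that $\nu(W)\le\nu(W\cap H)$, with equality for general
$H$ by Bertini's theorem.
\end{s}

The next lemma should be compared with the description of two-dimensional Ulrich
split rings in \cite{DDD}.

\begin{lemma}\label{two}
Let $(S,\n,k)$ be a two-dimensional complete Cohen--Macaulay local ring of
minimal multiplicity $e\ge2$. Put $N=\Hom_S(\Omega^2_Sk,\omega_S)$ and
$D=\Proj\gr_\n S\subseteq\PP^e$. If the image of $\fa(N)\cap\n$ in $\n/\n^2$ has
codimension at most one, then $\nu(D)\le2$.
\end{lemma}

\begin{proof}
Let $\W$ be the sheaf on $D$ associated with $(\gr_\n\omega_S)(-1)$. By \ref{gr},
$\W$ and $\OO_D$ are Cohen--Macaulay of multiplicity $e$, with $\chi(\W)=-1$ and
$\chi(\OO_D)=1$. The Rees module of $\omega_S$ has full support on the blow-up of
$\n$, so $\W$ has support $D$. Put $\mathcal H=\Hom(\W,\OO_D)$.

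{\sc Step 1}. Let $E$ be a reduced irreducible component of $D$, with function
field $K$. We claim that the image $\mathcal H_E$ of $\mathcal H$ in
$\Hom_K(\W\otimes K,K)$ has dimension at least two over $k$.

Let $J$ be a minimal reduction of $\n$. By \eqref{syz}, $\n$ kills
$\Omega^2_Sk\otimes S/J$, and hence also its canonical dual $N/JN$. The socles of
$S/J$ and $\omega_S/J\omega_S$ lie in their radicals. So every map from $N$ to
$S$ or $\omega_S$ has image in $\n$ or $\n\omega_S$, respectively.

Let $y_0,\dots,y_e$ generate $\n$, so that $\Omega^2_Sk\subseteq S^{e+1}$ is
their module of relations. Let $\pi:\omega_S^{e+1}\to N$ be restriction, and let
$\kappa$ be the map from $N$ to a sum of copies of $\omega_S$ given by evaluation
at the Koszul relations. Then
\[
\kappa\pi(w_0,\dots,w_e)=(y_iw_j-y_jw_i)_{i<j},\qquad \pi(y_0w,\dots,y_ew)=0.
\]
The linear forms vanishing on $E$ form a space of dimension at most $e-1$. So
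there is $y\in\fa(N)\cap\n$ whose class in $\n/\n^2$ does not vanish on $E$.
Write $y\cdot1_N=\sum_j\psi_j\varphi_j$ with $\varphi_j:N\to S$ and
$\psi_j:S\to N$, and put $\varphi_j\pi=(\varphi_{j0},\dots,\varphi_{je})$. We get
\[
y\cdot\kappa\pi=\sum_j(\kappa\psi_j)(\varphi_j\pi),\qquad
\sum_iy_i\varphi_{ji}=0 .
\]
Each of $y$, $\kappa\pi$, $\kappa\psi_j$ and $\varphi_j\pi$ raises the $\n$-adic
filtration by one. So both identities hold for the induced graded maps of degree
one. In particular, the $\varphi_{ji}$ induce elements of $\mathcal H$.

Now tensor with $K$. The Koszul map of the nonzero vector
$(y_0,\dots,y_e)$ has rank $e$, so $y\cdot\kappa\pi$ has rank at least $e$. Hence
the rows $(\varphi_{j0},\dots,\varphi_{je})$ span a $K$-space of dimension at
least $e$. In particular $\mathcal H_E\neq0$. If $\mathcal H_E=k\varphi$, then
$\varphi_{ji}=c_{ji}\varphi$ with $c_{ji}\in k$, and each linear form
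$\sum_ic_{ji}y_i$ vanishes on $E$. The rows then span a space of dimension at
most $e-1$. This contradiction proves the claim.

{\sc Step 2}. By Step 1, a general $\varphi\in\mathcal H$ is surjective at every
generic point of $D$. Comparing multiplicities, it is bijective there. Thus it is
injective, and its cokernel has length $\chi(\OO_D)-\chi(\W)=2$.

For each $E$ choose a dense open subset $E^\circ$ that meets no other component,
along which $\W$ is invertible and $\mathcal H$ has no common zero. Vanishing at
$p\in E^\circ$ defines a hyperplane in $\mathcal H$. By Step 1 these hyperplanes
are not all equal, so their union is a dense constructible set. A general
$\varphi$ therefore vanishes at a point $p$ of each $E^\circ$. Near $p$ it is
given by a regular non-unit $f$, and the length of $\OO_{D,p}/(f)$ is at least
the multiplicity of $E$ in $D$. Summing over $E$ gives $\nu(D)\le2$.
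\end{proof}

Call a family of linear forms \emph{large} if it is the image of an irreducible
variety under a morphism and spans a subspace of codimension at most one. The
linear forms vanishing on a variety of positive dimension have codimension at
least two. So a general member of a large family cuts such a variety properly.

\begin{prop}\label{sections}
Every large family in $V$ has a member $x$, cutting $X$ properly, with the
following property: whenever $x_2,\dots,x_{d-2}\in V$ and
$D=X\cap\{x=x_2=\dots=x_{d-2}=0\}$ is a curve, we have $\nu(D)\le2$.
\end{prop}

\begin{proof}
Shrinking the parameter variety does not change the span, so we may assume that
all members cut $X$ properly. Put $T=\Hom_R(\Omega^dk,\omega)$, and let $F\to T$
be a free cover. For a member $x$ let $M_x=\Omega T+xF\subseteq F$. There is an
exact sequence
\[
0\to\Omega T\to M_x\to T\to0,
\]
in which $xf$ is sent to the image of $f\in F$. So $M_x$ is $\MCM$ of
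multiplicity $e(F)$. The map $x:F\to M_x$ shows that $x\in\fa(M_x)$. It also
induces a section of $M_x/xM_x\to T/xT$.

By Lemma \ref{avoid}, we can choose $x$ so that $\fa(M_x)$ contains the span of
the family. Let $S=R/(x,x_2,\dots,x_{d-2})$. Then $M_x\otimes S$ has the direct
summand $T\otimes S\cong\Hom_S(\Omega^d_Rk\otimes S,\omega_S)$. By \eqref{syz},
the latter has the direct summand $\Hom_S(\Omega_S^2k,\omega_S)$. Now apply Lemma
\ref{two}.
\end{proof}

We use the del Pezzo--Bertini theorem, valid in every characteristic \cite{EHa}.
It says that a nondegenerate integral projective variety whose degree exceeds its
codimension by one is a linear space, a quadric, a possibly singular rational
normal scroll, the Veronese surface, or a cone over the Veronese surface.

\begin{lemma}\label{surface}
Let $X'\subseteq\PP^{e+1}$ be a surface cut out of $X$ by $d-3$ linear forms.
Suppose that every large family of linear forms on $\PP^{e+1}$ has a member
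cutting $X'$ in a curve with $\nu\le2$. Then $X'$ is a smooth rational normal
scroll or the Veronese surface.
\end{lemma}

\begin{proof}
We have $\nu(X')\le2$. Suppose that $[X']=[X_1]+[X_2]$, where the integral
surfaces $X_i$ may coincide. Since $e\ge3$, we may assume $\deg X_1\ge2$.

A general hyperplane section $D$ has cycle $[E_1]+[E_2]$, with $E_i\subseteq X_i$
integral. It is arithmetically Cohen--Macaulay with $\chi(\OO_D)=1$, so
$H^1(\OO_D)=0$ and $E_i\cong\PP^1$. The ideal $\mathcal I\subseteq\OO_D$ of $E_1$
has cycle $[E_2]$ and no nonzero subsheaf of finite length. It is therefore a
line bundle on $E_2$, and $\chi(\mathcal I)=0$. Thus $H^1(\mathcal I(1))=0$, and
$E_1$ is a rational normal curve in its span. It follows that $X_1$ has minimal
degree in its span.

So $X_1$ is a cone over a curve, a smooth scroll, or the Veronese surface.
Consider, respectively, the linear forms that vanish at the vertex, those that
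vanish on some line of the ruling, and those whose restriction to $\PP^2$ is a
product of two linear forms. Each family is large; in the second case this is
because two lines of the ruling are disjoint. A member that cuts $X'$ properly
cuts at least two components on $X_1$, counted with multiplicity, and at least
one on $X_2$. This contradicts the hypothesis.

Hence $\nu(X')=1$, and the Cohen--Macaulay scheme $X'$ is integral of minimal
degree. It is not a cone, since a proper section through the vertex would have
$\nu=e\ge3$.
\end{proof}

\begin{prop}\label{cone}
We have $d=3$, and $X$ is a smooth scroll or the Veronese surface.
\end{prop}

\begin{proof}
For $d=3$, combine Proposition \ref{sections} and Lemma \ref{surface}. Suppose
$d\ge4$. Proposition \ref{sections}, applied to the family $V$, gives a surface
section $X'$ all of whose proper hyperplane sections have $\nu\le2$. A smooth
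surface scroll of degree at least three has a hyperplane section containing two
lines of the ruling and a further curve. So $X'$ is the Veronese surface, by
Lemma \ref{surface}.

Then $\nu(X)=1$, so $X$ is integral of minimal degree $4$. It is not a scroll,
because $X'$ contains no line. Thus it is a cone; let $p$ be a point of its
vertex. Apply Proposition \ref{sections} to the forms vanishing at $p$, and take
$x_2,\dots,x_{d-2}$ general among these forms. The resulting curve is a cone of
degree $4$, so it has $\nu=4$, a contradiction.
\end{proof}

\begin{s}\label{lift}
We pass from $X$ to $R$ by the standard lifting of vector bundles. Let $Y$ be the
blow-up of $\m$. Then $X\subseteq Y$ is a Cartier divisor with
$\m^j\OO_Y/\m^{j+1}\OO_Y=\OO_X(j)$. Let $\E$ be a vector bundle on $X$ with
\[
H^2(X,\mathcal End(\E)(j))=0=H^1(X,\E(j))\qquad\text{for all }j\ge1 .
\]
The first condition allows us to extend $\E$ to every infinitesimal neighbourhood
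of $X$. By Grothendieck's existence theorem it extends to a bundle
$\widetilde\E$ on $Y$. Serre vanishing and descending induction give
$H^1(Y,\m^j\widetilde\E)=0$ for $j\ge1$. So the $\m$-stable filtration
$H^0(Y,\m^j\widetilde\E)$ of $M=H^0(Y,\widetilde\E)$ has associated graded module
$\bigoplus_{j\ge0}H^0(X,\E(j))$. In particular, sections of $\E$ lift. If this
graded module is generated in degree zero, the filtration is the $\m$-adic one.

Taking $\widetilde\E=\OO_Y$ gives $H^0(Y,\m\OO_Y)=\m$. Finally,
$\Pic Y\to\Pic X$ is bijective, since $H^1(\OO_X(j))=H^2(\OO_X(j))=0$ for
$j\ge1$.
\end{s}

\begin{theorem}\label{class}
Let $k$ be algebraically closed and let $R$ be thin with $d\ge3$. Then $R$ is a
hypersurface or is isomorphic to $R_{\rm scr}$ or $R_{\rm ver}$.
\end{theorem}

\begin{proof}
Assume that $R$ is not a hypersurface, and apply Proposition \ref{cone}. If $X$
is a scroll, let $H$ and $F$ be the classes of a hyperplane and of a ruling.

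Suppose that $X$ is a scroll with $e\ge4$. We lift a family of Ulrich bundles
known from the graded case; compare \cite{FP}. Put $\LL=\OO(H-F)$ and
$\LL'=\OO((e-1)F)$. Pushing forward to $\PP^1$ gives
$\dim\Ext^1(\LL',\LL)=e-2\ge2$ and $\Hom(\LL,\LL')=0$. So non-proportional classes
give non-isomorphic extensions $0\to\LL\to\E\to\LL'\to0$, and we obtain $|k|$
bundles $\E$. The twists of $\LL$ and $\LL'$ by $-H$ and $-2H$ have no
cohomology. Therefore $\bigoplus_jH^0(\E(j))$ is an $\MCM$ module generated in
degree zero \cite[Proposition 2.1]{ES}, and $H^1(\E(j))=0$ for all $j$.

For $j\ge1$, the bundle $\mathcal End(\E)\otimes\omega_X(-j)$ is filtered by line
bundles of negative degree on the rulings. So $H^2(\mathcal End(\E)(j))=0$ by
Serre duality. By \ref{lift} there is an $R$-module $M$ with
$\gr_\m M=\bigoplus_jH^0(\E(j))$. It is $\MCM$ of multiplicity $2e$, and it
determines $\E$. This contradicts thinness.

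Suppose that $X$ is the cubic scroll. There are sections $s,t$ of $\OO(F)$, $a$
of $\OO(H-F)$ and $b$ of $\OO(H-2F)$ such that $bs^2,bst,bt^2,as,at$ is a basis
of $H^0(\OO_X(1))$. Lift these line bundles and sections by \ref{lift}. The five
products then generate $\m$ and satisfy the equations of $R_{\rm scr}$. This
gives a surjection $R_{\rm scr}\to R$. It is an isomorphism, since
$R_{\rm scr}$ is a domain of dimension three.

If $X$ is the Veronese surface, lift $\OO_{\PP^2}(1)$ and a basis of its
sections. The square of the lifted bundle is $\m\OO_Y$, and the six products of
the sections give $R_{\rm ver}\cong R$ in the same way.
\end{proof}

\begin{remark}\label{finite}
Both rings have finite $\CM$-type \cite{AR}, \cite[Chapter 16]{Yo}. For
$R_{\rm ver}$, here is an argument that includes characteristic two. Grade
$P=k[[x,y,z]]$ by $\mathbb Z/2$. An $\MCM$ $R_{\rm ver}$-module $M$ is the even
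part of the graded reflexive $P$-module $M'=(M\otimes P)^{**}$. The module
$H^2_\m(M')$ is purely odd, so $x,y,z$ kill it and its dual $\Ext^1_P(M',P)$.
Since $M'$ has projective dimension at most one, it is a sum of shifted copies of
$P$ and $\Omega^2_Pk$. This leaves finitely many indecomposable $M$.
\end{remark}

\section{Discrete rings of dimension two}

The aim of this section is to settle dimension two in every characteristic. As in
Dieterich's treatment of hypersurfaces \cite{Di}, periodicity produces a tube in
the Auslander--Reiten quiver. We then take a limit along the tube, following the
construction of generic modules in \cite{Kr}.

\begin{theorem}\label{dimtwo}
Let $k$ be algebraically closed and let $R$ be discrete with $d=2$. Then $R$ has
finite $\CM$-type.
\end{theorem}

\begin{proof}
The ring $R$ is an isolated singularity, hence a normal domain. For each
indecomposable $\MCM$ module $M$ there is an exact sequence
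\begin{equation}\label{ar}
0\to\tau M\to\vartheta M\to M,\qquad \tau M=(M\otimes\omega)^{**},
\end{equation}
whose maps are minimal left and minimal right almost split. For $M\not\cong R$ it
is the almost split sequence. For $M=R$ it is the fundamental sequence, whose
last map has cokernel $k$; see \cite{Au} and \cite[Chapter 11]{Yo}. With this
translation, the Auslander--Reiten quiver is a stable translation quiver on which
rank is additive. Since $\tau$ preserves rank and $R$ is discrete, every vertex
is periodic.

Suppose that $R$ has infinite $\CM$-type. Then rank is unbounded on each
component \cite[Theorem 6.2]{Yo}. A connected periodic stable translation quiver
with an unbounded positive additive function is a tube
$\mathbb ZA_\infty/\langle\tau^n\rangle$ \cite{HPR}. (To allow for loops, apply
this to the bipartite double cover, and note that every automorphism of a tube is
a power of $\tau$.) Fix a component. Let $L_i$ be the sum of its $n$ modules at
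level $i\ge1$, and put $L_0=0$. Then $\tau L_i\cong L_i$ and
$\vartheta L_i\cong L_{i+1}\oplus L_{i-1}$. The rank at level $i$ is $i$ times
the rank at level $1$, so $R$ is not a summand of $L_i$ for $i\ge2$.

{\sc Step 1}. We choose $u_i:L_i\to L_{i+1}$ and $p_i:L_{i+1}\to L_i$ such that
\begin{equation}\label{mesh}
0\to L_i\xrightarrow{\binom{u_i}{p_{i-1}}}L_{i+1}\oplus L_{i-1}
\xrightarrow{(p_i,\,-u_{i-1})}L_i
\end{equation}
is isomorphic to the sum of the sequences \eqref{ar} at level $i$. In particular,
$p_iu_i=u_{i-1}p_{i-1}$. For $i=1$ there is nothing to arrange.

Suppose that this has been done below level $i$. Modulo $\rad^2$, the map
$u_{i-1}$ represents the arrows from level $i-1$ to level $i$. So it can be
completed to a sum $(p_i,-u_{i-1})$ of minimal right almost split maps. Let
$\binom{u'}{p'}$ be the kernel. We claim that every map $f:L_i\to L_j$ with $j<i$
factors through $p_j$. Indeed $f$ is radical, so $f=p_jg+u_{j-1}h$. By induction
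on $j$ we have $h=p_{j-1}h'$, and then $f=p_j(g+u_jh')$.

Thus $p'=p_{i-1}\gamma$ for an endomorphism $\gamma$ of $L_i$. On no
indecomposable summand of $L_i$ does $p'$ lie in $\rad^2$, so on none is $\gamma$
radical. These summands are pairwise non-isomorphic, so $\gamma$ is invertible.
Put $u_i=u'\gamma^{-1}$.

{\sc Step 2}. Put $L_j'=p_j(L_{j+1})$ and $\iota_j=u_{j-1}\cdots u_1:L_1\to L_j$.
The last map of \eqref{mesh} is onto for $i\ge2$, so induction gives
$L_j=L_j'+\iota_j(L_1)$. Also $\iota_j(L_1')\subseteq L_j'$ and
$p_j\iota_{j+1}=0$. It follows that $L_j/L_j'$ is a quotient of $L_1/L_1'$, so it
has length at most one, and that $p_j(L'_{j+1})=L'_j$.

Let $T=\varprojlim(L_j,p_j)$. The projection $T\to L_j$ has image $L_j'$. Make
$T$ an $R[[t]]$-module by
\[
t\,(a_1,a_2,\dots)=(0,u_1a_1,u_2a_2,\dots).
\]
Exactness of \eqref{mesh} shows that the $u_i$ are injective, and that an element
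with $a_1=0$ lies in $tT$. Hence $T/t^jT\cong L_j'$ for all $j$, and $T$ is
finitely generated over $R[[t]]$. The parameters $z_1,z_2$ are regular on each
$L_j$. They remain regular on $T$, since a relation $z_2a=z_1b$ in $L_j$ gives
$a=z_1c$ for a unique $c$.

{\sc Step 3}. The $k[[t]]$-module $\overline T=T/\q T$ is finitely generated. It
has infinite length, because the ranks of the $L_j'$ are unbounded. Let
$K=k((t))$. By flat base change, $T\otimes_{R[[t]]}R_K$ is an $\MCM$
$R_K$-module, and its reduction modulo $\q$ is $\overline T[1/t]\ne0$. By Lemma
\ref{field}(1), $\overline T[1/t]\cong N\otimes_kK$ for a $\Lambda$-module
$N\neq0$. Clearing denominators gives an injection $N[[t]]\to\overline T$ with
cokernel of finite length. Reducing modulo $t^j$, we obtain $\Lambda$-linear maps
\[
N^{j}\to L_j'/\q L_j'\to L_j/\q L_j
\]
whose kernels and cokernels have length bounded independently of $j$.

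Let $N_0$ be an indecomposable summand of $N$. Let $N_0\to N_1$ be a left almost
split map of $\Lambda$-modules, with cokernel $N_2$. The multiplicity of $N_0$ as
a direct summand of a $\Lambda$-module $P$ is
\[
\dim_k\Hom(N_0,P)-\dim_k\Hom(N_1,P)+\dim_k\Hom(N_2,P).
\]
Each term changes by a bounded amount along a map with bounded kernel and
cokernel. So the multiplicity of $N_0$ in $L_j/\q L_j$ tends to infinity. But
$L_j/\q L_j$ has exactly $n$ indecomposable summands by \ref{red}(a). This
contradiction finishes the proof.
\end{proof}

\section{$\MCM$ modules of a given $\uh$-length}

We now return to an arbitrary infinite perfect field $k$ and combine the previous
sections. The next theorem supplies the first infinite family.

\begin{theorem}\label{thin}
If $R$ is an isolated singularity of infinite $\CM$-type, then there are $|k|$
non-isomorphic indecomposable $\MCM$ modules of the same multiplicity.
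\end{theorem}

\begin{proof}
Otherwise $R$ is thin, and $R'=R_{\bar k}$ is discrete by Lemma \ref{field}(2).
We show that $R'$ has finite $\CM$-type. Over an algebraically closed field, an
isolated singularity of infinite $\CM$-type has infinitely many indecomposable
$\MCM$ modules of some multiplicity if it has dimension at most one
\cite[\S2, Theorems 2.3 and 2.5]{LW2}, or if it is a hypersurface
\cite{Di,PoR}, \cite[Theorem 5.1]{LW2}. This settles those cases. If $d=2$, use
Theorem \ref{dimtwo}. In the remaining case, use Theorem \ref{class} and Remark
\ref{finite}.

Finite $\CM$-type descends along flat local maps with Cohen--Macaulay closed
fibre \cite[Theorem 1.6]{Wi}. So $R$ has finite $\CM$-type, a contradiction.
\end{proof}

Corollary \ref{B} is an immediate consequence.

\begin{proof}[Proof of Theorem \ref{A}]
If there is a big module as in the statement, then $R$ has infinite $\CM$-type by
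\cite[Theorem 1.2]{BFS}. Given the system of parameters of \ref{red}, a set of
indecomposable $\MCM$ modules has bounded multiplicity if and only if it has
bounded $\uh$-length \cite[Lemmas 2.8 and 2.9]{BFS}. So Theorem \ref{thin} yields
infinitely many indecomposables of the same $\uh$-length.

By the theorem of Fotouhi, Martsinkovsky and Salarian \cite{FMS}, if one
$\uh$-length is attained by infinitely many indecomposable lattices over an
order, then infinitely many $\uh$-lengths are. The isolated singularity $R$ is an
order in their sense, and its lattices are the $\MCM$ modules. This proves the
assertion on $\uh$-length. Each of these families contains an infinite subfamily
of constant multiplicity. These multiplicities are unbounded, since the
$\uh$-lengths are.
\end{proof}

When $k$ is algebraically closed, one may use \cite[Theorem 5.3]{LW2} in place of
\cite{FMS}. That result preserves the cardinality of the family, so all the
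families in Theorem \ref{A} can then be taken of cardinality $|k|$.

We close by extending the characterization in \cite[Theorem 1.5]{BFS}.

\begin{cor}
Let $R$ be a complete equicharacteristic Cohen--Macaulay local ring with infinite
perfect residue field $k$. The following are equivalent.
\begin{enumerate}
\item $R$ has finite $\CM$-type.
\item A balanced big $\CM$ module has an $\m$-primary cohomological annihilator
if and only if it is a direct sum of finitely generated modules.
\item Each multiplicity is attained by only finitely many indecomposable $\MCM$
modules.
\item $R$ is an isolated singularity, and each sufficiently large $\uh$-length is
attained by only finitely many indecomposable $\MCM$ modules.
\item $R$ is an isolated singularity with fewer than $|k|$ indecomposable $\MCM$
modules.
\end{enumerate}
If $k$ is algebraically closed, $d\ge3$ and $R$ is not a hypersurface, then these
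conditions hold exactly when $R\cong R_{\rm scr}$ or $R\cong R_{\rm ver}$.
\end{cor}

\begin{proof}
The equivalence of (1) and (2) is \cite[Theorem 1.5]{BFS}. Discrete rings are
isolated singularities, so (1) implies (3), (4) and (5). For the same reason,
Theorem \ref{thin} shows that each of (3) and (5) implies (1). Theorem \ref{A}
shows that (4) implies (1). The last assertion follows from Theorem \ref{class}
and Remark \ref{finite}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} {\sc M. Auslander}, {\sl Rational singularities and almost split
sequences}, Trans. Amer. Math. Soc. {\bf 293} (1986), 511--531.

\bibitem{AR} {\sc M. Auslander and I. Reiten}, {\sl The Cohen--Macaulay type of
Cohen--Macaulay rings}, Adv. Math. {\bf 73} (1989), 1--23.

\bibitem{BFS} {\sc A. Bahlekeh, F. S. Fotouhi and Sh. Salarian},
{\sl Representation-theoretic properties of balanced big Cohen--Macaulay
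modules}, Math. Z. {\bf 293} (2019), 1673--1709.

\bibitem{Ba} {\sc R. Bautista}, {\sl On algebras of strongly unbounded
representation type}, Comment. Math. Helv. {\bf 60} (1985), 392--399.

\bibitem{Bo} {\sc K. Bongartz}, {\sl Indecomposables are standard}, Comment.
Math. Helv. {\bf 60} (1985), 400--410.

\bibitem{BGS} {\sc R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer},
{\sl Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math.
{\bf 88} (1987), 165--182.

\bibitem{DDD} {\sc H. Dao, S. Dey and M. Dutta}, {\sl Ulrich split rings},
arXiv:2210.03872.

\bibitem{Di} {\sc E. Dieterich}, {\sl Reduction of isolated singularities},
Comment. Math. Helv. {\bf 62} (1987), 654--676.

\bibitem{EHa} {\sc D. Eisenbud and J. Harris}, {\sl On varieties of minimal
degree (a centennial account)}, Proc. Sympos. Pure Math. {\bf 46}, Part 1 (1987),
3--13.

\bibitem{EH} {\sc D. Eisenbud and J. Herzog}, {\sl The classification of
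homogeneous Cohen--Macaulay rings of finite representation type}, Math. Ann.
{\bf 280} (1988), 347--352.

\bibitem{ES} {\sc D. Eisenbud and F.-O. Schreyer}, {\sl Resultants and Chow forms
via exterior syzygies}, J. Amer. Math. Soc. {\bf 16} (2003), 537--579.

\bibitem{FP} {\sc D. Faenzi and J. Pons-Llopis}, {\sl The Cohen--Macaulay
representation type of projective arithmetically Cohen--Macaulay varieties},
\'Epijournal G\'eom. Alg\'ebrique {\bf 5} (2021).

\bibitem{FMS} {\sc F. S. Fotouhi, A. Martsinkovsky and Sh. Salarian}, {\sl Orders
of bounded and strongly unbounded lattice type}, arXiv:1805.09739.

\bibitem{HPR} {\sc D. Happel, U. Preiser and C. M. Ringel}, {\sl Vinberg's
characterization of Dynkin diagrams using subadditive functions with application
to DTr-periodic modules}, Lecture Notes in Math. 832, Springer, 1980, 280--294.

\bibitem{HY} {\sc N. Hiramatsu and Y. Yoshino}, {\sl Krull--Gabriel dimension and
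Cohen--Macaulay representations}, arXiv:2608.04491.

\bibitem{HL1} {\sc C. Huneke and G. J. Leuschke}, {\sl Two theorems about maximal
Cohen--Macaulay modules}, Math. Ann. {\bf 324} (2002), 391--404.

\bibitem{HL2} {\sc C. Huneke and G. J. Leuschke}, {\sl Local rings of countable
Cohen--Macaulay type}, Proc. Amer. Math. Soc. {\bf 131} (2003), 3003--3007.

\bibitem{KT} {\sc T. Kobayashi and R. Takahashi}, {\sl On the ubiquity of
uniformly dominant local rings}, arXiv:2603.10810.

\bibitem{Kr} {\sc H. Krause}, {\sl Generic modules over Artin algebras}, Proc.
London Math. Soc. {\bf 76} (1998), 276--306.

\bibitem{LW1} {\sc G. J. Leuschke and R. Wiegand}, {\sl Cohen--Macaulay
Representations}, Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem{LW2} {\sc G. J. Leuschke and R. Wiegand}, {\sl Brauer--Thrall theory for
maximal Cohen--Macaulay modules}, in: Commutative Algebra, Springer, 2013,
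577--592; arXiv:1211.3172.

\bibitem{Ma} {\sc H. Matsumura}, {\sl Commutative Ring Theory}, Cambridge Univ.
Press, 1989.

\bibitem{Na} {\sc T. Nakamura}, {\sl Indecomposable pure-injective objects in
stable categories of Gorenstein-projective modules over Gorenstein orders}, with
an appendix by R. Laking, arXiv:2209.15630.

\bibitem{PoR} {\sc D. Popescu and M. Roczen}, {\sl The second Brauer--Thrall
conjecture for isolated singularities of excellent hypersurfaces}, Manuscripta
Math. {\bf 71} (1991), 375--383.

\bibitem{PR} {\sc C. Psaroudakis and W. Rump}, {\sl Exact categories, big
Cohen--Macaulay modules and finite representation type}, J. Pure Appl. Algebra
{\bf 226} (2022); arXiv:2001.04419.

\bibitem{Sa} {\sc J. D. Sally}, {\sl On the associated graded ring of a local
Cohen--Macaulay ring}, J. Math. Kyoto Univ. {\bf 17} (1977), 19--21.

\bibitem{Ta} {\sc R. Takahashi}, {\sl Classifying thick subcategories of the
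stable category of Cohen--Macaulay modules}, Adv. Math. {\bf 225} (2010),
2076--2116.

\bibitem{Wi} {\sc R. Wiegand}, {\sl Local rings of finite Cohen--Macaulay type},
J. Algebra {\bf 203} (1998), 156--168.

\bibitem{Yo} {\sc Y. Yoshino}, {\sl Cohen--Macaulay Modules over Cohen--Macaulay
Rings}, London Math. Soc. Lecture Note Ser. 146, Cambridge Univ. Press, 1990.

\end{thebibliography}
\end{document}
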